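\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\id}{id}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}\newcommand{\E}{\mathbb E}\newcommand{\cO}{\mathcal O}
\newcommand{\h}{\mathfrak h}\newcommand{\fa}{\mathfrak a}\newcommand{\one}{\mathbf 1}
\newcommand{\so}{\mathfrak{so}}\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
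\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introthm}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[The Beauville--Voisin conjecture for $K3^{[n]}$-type]{The Beauville--Voisin conjecture for irreducible symplectic varieties of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Beauville--Voisin conjecture for every projective deformation of a Hilbert scheme of points on a K3 surface: a polynomial in divisors and Chern classes vanishes in the rational Chow ring as soon as it vanishes in cohomology. There is no restriction on the dimension, the polarization or the Picard number. The proof rests on an explicit description of the Chow motive as an algebra.
\end{abstract}
\maketitle

\section{Introduction}

An \emph{irreducible symplectic variety} is a simply connected smooth complex projective variety whose holomorphic two-forms are the multiples of one symplectic form. It is of \emph{$K3^{[n]}$-type} if it deforms to the Hilbert scheme $S^{[n]}$ of a K3 surface $S$. For each $n\ge2$ these varieties form infinitely many families of dimension $20$, and only a few of the families have a known projective construction.

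Our aim is to prove the following (see Theorem \ref{thm:BV}):

\begin{introthm}
Let $X$ be an irreducible symplectic variety of $K3^{[n]}$-type. Then the cycle class map is injective on the subalgebra of $\CH_\Q(X)$ generated by the divisor classes and the Chern classes $c_i(T_X)$.
\end{introthm}

For K3 surfaces this is the theorem of Beauville and Voisin \cite{BV}. It was conjectured for all irreducible symplectic varieties by Beauville \cite{Bea} for divisors, and by Voisin \cite{Voi08} in the above form. Rie\ss{} showed that birational irreducible symplectic varieties have isomorphic Chow rings, and deduced that both conjectures are birational invariants \cite{Rie14}.

For divisors alone, the theorem was known when $X$ has an isotropic divisor class \cite{Rie16} and for Hilbert schemes \cite{MN,Obe21}. With Chern classes, it was known for $S^{[n]}$ when $n$ is bounded in terms of the transcendental rank of $S$, or when $S$ has a finite-dimensional motive \cite{Voi08,Yin,MN}. Explicit families in low dimension are studied in \cite{Voi08,Fer,LV,Maz,Aka}, and generalized Kummer varieties in \cite{Fu}.

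There are two difficulties. The first is that rational equivalences specialize but need not deform, so that results on Hilbert schemes say nothing about a very general $X$. We overcome it by determining the motive of $X$ (see Theorem \ref{thm:motive}):

\begin{introthm}
The Chow motive of $X$, with its product and its Chern classes, is obtained from its summand of degree two by the formulas that describe the cohomology of $S^{[n]}$.
\end{introthm}

For Hilbert schemes, compare \cite{LS,NOY}. The second difficulty is that in large dimension the cohomology of $X$ has determinantal relations which only express that $b_2(X)=23$. Lifting all of these to the powers of $X$ would amount to Kimura's finite-dimensionality conjecture (cf.\ \cite{Yin}), which we do not assume. We show in Section \ref{sec:main} that they are not needed for Chern classes.

The proof of the second theorem occupies Sections \ref{sec:moduli}--\ref{sec:mult}. We place a generic $X$ in an infinite collection of moduli spaces. An identity between Fourier--Mukai functors determines their motives up to a filtration. Lagrangian correspondences between them then split the filtration.

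Several ideas come from earlier work. The formula for the diagonal is Markman's \cite{Mar02}, and deforming the derived category of $S$ inside that of a moduli space is an idea of Markman and Mehrotra \cite{MM}. Proposition \ref{prop:functors}(1) is due to Addington \cite{Add} and to \cite{MM} for Hilbert schemes; see \cite{ADM} for torsion sheaves. Our proof of it is modelled on arguments for categorical $\slt$-actions \cite{CL}. The correspondences are relatives of Voisin's triangle varieties \cite{Voi22}, and they act by the residue formula of Joyce's vertex algebras \cite{Joy}. The last step imitates Lehn's commutator calculation \cite{Leh}.

\section{Preparations}\label{sec:prep}

Motives are contravariant Chow motives, so $\CH^p_\Q(X)=\Hom(\one(-p),\h(X))$. We extend their coefficients to $\C$ where necessary. A \emph{vector} of an object $V$ is a morphism $\one\to V$. We also use symbols such as $\zeta\in V$ as placeholders for arguments, so that a multilinear formula denotes a morphism.

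\subsection{A Gaussian functional}
Let $V=N_\C\oplus T$ be an object of a pseudo-abelian $\C$-linear tensor category, with a non-degenerate symmetric form. We assume that $N_\C$ is a plane spanned by vectors and that its orthogonal complement $T$ has dimension $22$. A morphism between tensor constructions on $V$ is \emph{standard} if it is a combination of Brauer diagrams, i.e.\ built from permutations, the form, its inverse and vectors of $N_\C$. For $T=\C^{22}$, the diagrams with at most $44$ ends in $T$ are linearly independent. Larger diagrams are not, and their relations are not known to hold for motives.

Fix $a\in N_\C$ with $a^2=2n-2>0$. Consider the algebra $\Sym(\bigoplus_{k\ge1}V)$ of polynomial functions of a series
\[x(t)=a+x_1t+x_2t^2+\cdots.\]
Write $\zeta(t)=\la\zeta,x(t)\ra=\sum\zeta_kt^k$, and give $\zeta_k$ degree $k$. Let $\D_a$ be the subalgebra of functions invariant under $x(t)\mapsto e^{st}x(t)$. If $o$ is a vector with $\la o,a\ra\neq0$, then $\D_a$ is identified with the algebra of all functions on the slice $o_1=0$. Unless stated otherwise we use the slice $a_1=0$.

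A homogeneous functional $\psi$ vanishes on $\D_a$ if it vanishes on all products
\begin{equation}\label{eq:inv}
\zeta^1(m_1)\cdots\zeta^p(m_p)\quad\text{with }\textstyle\sum m_i=0 .
\end{equation}
Indeed, the quotients $\psi(\prod\zeta^i(m_i))/\sum m_i$ then define a functional whose composite with the derivation $x(t)\mapsto tx(t)$ is $\psi$.

Given series $g(t)$ and $C(t,t')$, define $\E_{g,C}$ by Wick's rule: it sends $\prod\zeta^i(t_i)$ to the sum over all partitions of the factors into singletons and pairs, where a singleton contributes $\la\zeta^i,a\ra g(t_i)$ and a pair contributes $\la\zeta^i,\zeta^j\ra C(t_i,t_j)$. We write $\E$ for the case of the Bessel functions $g=J_0(2t)$, $f=J_1(2t)$ and
\begin{equation}\label{eq:C}
C(t,t')=\sum_{k\ge1}(-1)^{k-1}kJ_k(2t)J_k(2t')=\frac{tt'}{t+t'}\big(f(t)g(t')+g(t)f(t')\big).
\end{equation}
The sum telescopes because $kJ_k(2t)=t(J_{k-1}(2t)+J_{k+1}(2t))$. Let $\phi:\D_a\to\one$ be $\E$ in degree $2n$ and zero in all other degrees.

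\subsection{The standard algebra}

\begin{proposition}\label{prop:standard}
The algebra $\D_a$ has a graded quotient $R_a$, split by a standard morphism, on which the pairing $\phi(hh')$ is perfect. One has $R_a^0=\one$ and $R_a^1=a^\perp$. Multiplication by $R^1_a$ extends to an action of the Looijenga--Lunts--Verbitsky algebra $\so(a^\perp\oplus\C^2)$ by standard morphisms, in which $\so(a^\perp)$ acts naturally.

If $V=H^*(S,\C)$ and $x(t)$ is the Mukai vector of the universal ideal sheaf, then $R_a=H^*(S^{[n]},\C)$ and $\phi$ is integration.
\end{proposition}

\begin{proof}
It suffices to treat the universal case, where all diagrams are independent. Write $V=\C1\oplus T\oplus\C o$ like the cohomology of a K3 surface, with $a=1+(1-n)o$. Let $R_a$ be the part of weight $n$ of the Fock space of the Nakajima operators, $[\fa_k(\gamma),\fa_{-k}(\gamma')]=-k\int\gamma\gamma'$. It carries a perfect pairing.

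For a K3 surface, multiplication by the $x_k$ and the dual Lefschetz operators are given by explicit normally ordered expressions in the $\fa_k$; see \cite{LQW} and \cite{Obe21}. The class of a small diagonal is a sum of terms that involve the form on $T$ at most once. So each monomial in these expressions has at most two indices in $T$, and the same expressions define operators in the universal case.

The following properties are identities between normally ordered expressions with fewer than $44$ such indices: the $x_k$ are self-adjoint and commute; the relations of $\so(a^\perp\oplus\C^2)$ hold; and $\so(a^\perp)$ acts naturally on $x(t)$ up to rescaling by $e^{st}$. They hold for K3 surfaces, the last one by \cite{Mar08}. Hence they hold universally.

Filter the Fock space by the total weight of the factors other than $\fa_{-1}(1)$. The $k$-th Chern character operator of \cite{LQW} has as leading term a non-zero multiple of $\fa_{-k-1}(\gamma)\fa_1(o)^{k+1}$. So $\fa_{-1}(1)^n/n!$ is a cyclic vector, and $R_a$ is a split quotient of $\D_a$, here taken on the slice $o_1=0$.

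It remains to compute its integration functional. With $\fa(\gamma,y)=\sum\fa_k(\gamma)y^{-k}$ and $\zeta\in T$, the formulas of \cite{LQW} read
\[o(t)=-[y^0]\,e^{t\fa(o,y)},\qquad \zeta(t)=[y^0]\,\fa(\zeta,y)e^{t\fa(o,y)}.\]
Between $\exp\fa_{-1}(1)$ and its dual, $\fa(o,y)$ may be replaced by $y-y^{-1}$ in any product of these operators. Since $e^{t(y-1/y)}=\sum J_k(2t)y^k$, the integral of such a product is given by $\E$. Thus the integral and $\phi$ agree on those products \eqref{eq:inv} in which all $\zeta^i$ lie in $o^\perp$.

Both functionals are $\so(a^\perp)$-invariant. This is an identity of diagrams without closed loops, so we may evaluate both on $T=\C^L$ with $L\gg p$. There a general tuple $(\zeta^i)$ can be rotated into $o^\perp$. Hence the functionals are equal.
\end{proof}

\section{Main theorem}\label{sec:main}

\subsection{Formulation}
Let $X$ be an irreducible symplectic variety of $K3^{[n]}$-type. By \cite{BV} we may assume $n\ge2$.

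\begin{theorem}\label{thm:BV}
A polynomial in divisor classes and Chern classes of $X$ that vanishes in $H^*(X,\Q)$ vanishes in $\CH_\Q(X)$.
\end{theorem}

We deduce it from the following statement, which is proved in Section \ref{ssec:end}.

\begin{theorem}\label{thm:motive}
There are a motive $V$ and a vector $a$ as in Section \ref{sec:prep}, and an isomorphism of algebras
\[\h(X)_\C\cong\bigoplus_{p=0}^{2n}R_a^p(-p).\]
The decomposition is defined over $\Q$, and its $p$-th summand realizes $H^{2p}(X)$. For $k>0$, the class $\ch_k(T_X)$ corresponds to the coefficient $\ch_k$ of $t^k$ in $\la x(-t),x(t)\ra$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:BV}}
The point is that inserting Chern classes preserves the shape of \eqref{eq:C}. Let $\tau_2,\tau_4,\dots,\tau_{2n}$ be formal variables, and let all other $\tau_j$ be zero.

\begin{lemma}\label{lem:tau}
There are $\omega\in\C[[\tau]]$, an odd series $f_\tau(t)$ and an even series $g_\tau(t)$ with $g_\tau(0)=1$, such that for all $Q$
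\[\E\big(e^{\frac12\sum\tau_j\ch_j}Q\big)=\omega\,\E_{g_\tau,C_\tau}(Q),\qquad
C_\tau=\frac{tt'}{t+t'}\big(f_\tau(t)g_\tau(t')+g_\tau(t)f_\tau(t')\big).\]
\end{lemma}

\begin{proof}
Regard series as columns and $C$ as a matrix. Let $\tau$ be the symmetric matrix $((-1)^k\tau_{k+l})_{k,l\ge0}$, and put $A=(1-C\tau)^{-1}$. Completing the square gives the first formula with $g_\tau=Ag$ and $C_\tau=AC$. The matrix $A$ preserves parity.

Multiplication by $t$ satisfies $\tau t+t^*\tau=0$. Hence
\[tC_\tau+C_\tau t^*=A(tC+Ct^*)A^*=\tilde f\tilde g^*+\tilde g\tilde f^*,\qquad \tilde f=Atf,\quad\tilde g=Atg .\]
Moreover $(1-C\tau)tg_\tau=tg+(tC+Ct^*)\tau g_\tau$ is a combination of $tf$ and $tg$. It is odd, so it is a multiple of $tg$. Thus $\tilde g=\kappa tg_\tau$ for a unit $\kappa\in\C[[\tau]]$. The series $\tilde f$ is even and has no constant term, so we may put $f_\tau=\kappa\tilde f/t$.
\end{proof}

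Since $\CH^1$ injects into cohomology, divisor classes are vectors of $R^1_a$. Write $a^\perp=\NS\oplus T^{\rm tr}$ and $b=\dim T^{\rm tr}$. Let $P\in\D_a^d$ be a cohomologically trivial polynomial in divisors and the $\ch_k$. By Proposition \ref{prop:standard} we must show that the morphism $Q\mapsto\phi(PQ)$ on $\D_a^{2n-d}$ is zero.

\smallskip\noindent\emph{The case $b\ge4$.}
Let $B$ be the polynomial ring in variables $f_1,f_3,\dots$ and $g_2,g_4,\dots$, where $f_k$ has weight $k+1$ and $g_k$ has weight $k$. With $g_0=1$, the right side of \eqref{eq:C} defines a covariance with coefficients in $B$. For a function $Q$ of degree $2n-d$, define $Q_p\in\Sym^p\NS\otimes B$ as follows. Replace $p$ factors $\zeta_k$ by $f_k\,{\rm pr}_{\NS}(\zeta)$ in all possible ways, and expand the other factors by Wick's rule. Then $Q_p$ lies in $\Sym^p\NS\otimes B_p$, where $B_p$ is spanned by the monomials of weight $2n-d+p$ with at least $p$ factors $f_k$. Differentiating Lemma \ref{lem:tau} at $\tau=0$ gives
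\[\E(PQ)=\sum_p\nu_p(Q_p)\]
for linear forms $\nu_p$ on $\Sym^p\NS\otimes B_p$ that depend only on $P$. This holds both for motives and in cohomology. It is enough to show that all $\nu_p$ vanish.

We test them in cohomology. Let $D\in\NS$. Using four orthogonal directions in the realization of $T^{\rm tr}$, choose isotropic vectors
\[o\in a/a^2+T^{\rm tr},\qquad \zeta\in D+T^{\rm tr},\qquad \xi,\eta\in T^{\rm tr},\]
which are pairwise orthogonal except that $\la\xi,\eta\ra=1$. Let $Q\in\D_a$ be the function that equals
\[\prod_{i=1}^p\zeta_{k_i}\cdot\prod_{i=1}^r\xi_1\eta_{l_i}\cdot\prod_io_{m_i}\]
on the slice $o_1=0$. It differs from this product by a multiple of $o_1$ involving only the same four vectors. That multiple contributes nothing to Wick's rule, since $g_1=0$. So $Q_{p'}=0$ for $p'\ne p$, and
\[Q_p=r!\,D^p\otimes\prod f_{k_i}\prod f_{l_i}\prod g_{m_i}.\]
These elements span $\Sym^p\NS\otimes B_p$. As $P$ is cohomologically trivial, $\nu_p=0$.

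\smallskip\noindent\emph{The case $b\le3$.}
The Hodge classes in the Mukai lattice of $X$ have rank at least $21$, so they contain a hyperbolic plane \cite{Nik}. Therefore $X$ is birational to a moduli space of sheaves on a K3 surface of Picard number at least $19$ \cite[Proposition 4]{Add2}. The motive of such a surface is finite-dimensional \cite{Ped}. So are the motives of the moduli space \cite{Bul} and of $X$ \cite{Rie14}. Hence $\bigwedge^{b+1}T^{\rm tr}=0$ by \cite{Kim}. By the second fundamental theorem of invariant theory, every cohomological relation between Brauer diagrams on $T^{\rm tr}$ follows from this one. \qed

\section{First applications}

In this section $X$ is again of $K3^{[n]}$-type, and $q$ is its Beauville--Bogomolov form.

\begin{corollary}
All monomials of degree $2n$ in divisors and Chern classes are multiples of a single zero-cycle $o_X$ of degree one. If $L$ is a divisor with $q(L)=0$ and $c$ is a monomial in Chern classes of degree greater than $2r$, then $L^{n-r}c=0$ in $\CH_\Q(X)$.
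\end{corollary}

\begin{proof}
By Theorem \ref{thm:BV} it suffices to argue in cohomology. The second relation holds for the symplectic form in place of $L$, by Hodge type. The local Torelli theorem extends it to all isotropic classes.
\end{proof}

\begin{corollary}
For an ample class $L$, multiplication by $L^{2n-2p}$ is an isomorphism between the summands of $\h(X)$ of degrees $2p$ and $4n-2p$, up to a Tate twist. The modified diagonal $\Gamma^{2n+1}(X,o_X)$ of \cite{OG} vanishes.
\end{corollary}

\begin{proof}
The first claim follows from Proposition \ref{prop:standard}. The decomposition of Theorem \ref{thm:motive} is multiplicative in the sense of \cite{SV}, so the small diagonal of $X^{2n+1}$ lies in the summand of degree $8n^2$. The modified diagonal is its projection to summands of degree at most $(2n+1)(4n-2)<8n^2$.
\end{proof}

\section{General facts on moduli spaces of stable objects}\label{sec:moduli}

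\subsection{A special fibre}\label{ssec:special}
Fix a polarization of $X$. By \cite[\S\S7, 9]{Mar11}, $H^2(X,\Z)=u_0^\perp$ for a primitive vector $u_0$ of the Mukai lattice $\widetilde H$. The position of $u_0$ and of the polarization in $\widetilde H$, together with an orientation, determines the polarized deformation type. Let $N\subset\widetilde H$ be the saturation of their span. It is positive definite of rank two. Fix a non-zero skew endomorphism $J$ of $N$.

By \cite{Nik} we can choose a Hodge structure on $\widetilde H$ whose lattice of Hodge classes is $N\oplus\Z\kappa$, with $\kappa^2=-b^2<-2$ for some $b\in N$. It has an isotropic Hodge class, so it belongs to a twisted K3 surface $(S,\alpha)$ \cite{Huy}. No Hodge class of square $-2$ is orthogonal to $N$. Hence there is a stability condition whose central charge is the projection to $N_{\mathbb R}\cong\C$ \cite{Bri,HMS}.

A semistable object whose class $a\in N$ is primitive is stable. By \cite{BM}, the moduli space $M_a$ of these objects is projective of $K3^{[n_a]}$-type, where $a^2=2n_a-2$. One has $H^2(M_a)=a^\perp$, and the class $\ell_a$ of $Ja$ is ample up to sign. After conjugating the Hodge structure if necessary, $M_{u_0}$ is a polarized deformation of $X$. We identify $M_{-a}$ with $M_a$ by the shift.

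Let $H_{ab}=\RHom(E_x,E_y)$ on $M_a\times M_b$, where $E$ denotes the universal objects. We always work on the $\mu_{a^2}$-gerbe over $M_a$ on which $E$ exists and $\det H_{aa}$ is trivial. This does not affect rational Chow groups.

Let $x(t)$ be the Mukai vector of $E$, graded by the degree on $M_a$. Markman's theorem (\cite{Mar08}, see \cite[\S2]{Obe22}) says that every isometry $\widetilde H_\C\cong H^*(S,\C)$ sending $a$ to $(1,0,1-n_a)$ induces an isomorphism of $H^*(M_a)$ with the cohomology ring of the Hilbert scheme, preserving the normalized $x(t)$ and the integral. A finite index subgroup of the monodromy group acts through such isomorphisms. The theorem applies here because $(M_a,E)$ is connected to a moduli space of untwisted sheaves by Fourier--Mukai equivalences and deformations \cite{BM,Yos}. In particular
\begin{equation}\label{eq:coh}
\textstyle\int_{M_a}=\phi\quad\text{on }\D_a\text{, in cohomology.}
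\end{equation}

\subsection{An identity of functors}
Fix $a$, and write $M=M_a$, $n=n_a$, $H=H_{aa}$. Away from the diagonal, $H$ is a bundle of rank $2n-2$ in degree $1$. Near the diagonal it is a complex $\cO\to\cO^{2n}\to\cO$ in degrees $0,1,2$, and the entries of either map generate the ideal of the diagonal \cite{Mar02}. In this section $q$ denotes the shift $[-1]$, and $[m]_q=1+q^2+\dots+q^{2m-2}$.

\begin{lemma}\label{lem:sym}
For $k=2n-1$, $2n-2$, $2n-3$, the truncation $\tau_{\le2n-2}\Sym^kH$ is $0$, $q^{2n-2}\cO$, $q^{2n-2}H^\vee$ respectively. The other non-zero cohomology sheaves are $\cO_\Delta$ in degrees $2n,2n+2,\dots,2k$.

Let $\partial:q^{2n-2}\cO\to\Sym^{2n-2}H$ be the resulting map. Multiplication by $\partial$, as a map $q^{2n-2}H\to\Sym^{2n-1}H$, is an isomorphism on $\mathcal H^{2n}$.
\end{lemma}

\begin{proof}
Locally, form the double complex with terms $\bigwedge^{k-i-j}\cO^{2n}$ in degree $k-i+j$, for $i,j\in\Z$. Its two Koszul differentials lower $i$ and raise $j$. Let $P$ and $P'$ be the subcomplexes $j\ge0$ and $i<0$. Then
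\[P/(P\cap P')=\Sym^kH,\qquad P'/(P\cap P')=q^{2n-2}\Sym^{2n-2-k}H^\vee .\]
Both $P$ and $P'$ are made of full Koszul complexes. Their cohomology is $\cO_\Delta$ in the even degrees $\ge2n$ and $\ge2k+2$ respectively. Moreover $P\cap P'$ agrees with $P'$ in degrees $\ge2n-1$. This gives the first two claims locally.

The line bundles that occur are trivial, since $\omega_M$ and $\det H$ are. For $k=2n-3$, comultiplying $\partial$ gives a global map $q^{2n-2}H^\vee\to\Sym^kH$. Its cone is supported on the diagonal and has Tor-amplitude $\ge-1$. By the acyclicity lemma the cone has no cohomology below degree $2n-1$, as required.

Finally, multiplication by the local generator of degree $2$ embeds $q^2\Sym^{2n-2}H$ into $\Sym^{2n-1}H$, with cokernel in degrees $<2n$. So it is surjective on $\mathcal H^{2n}$.
\end{proof}

Let $\Psi(A)=\RHom(E,A)$, a functor from $D^b(S,\alpha)$ to twisted complexes on $M$. Let $\Theta_k(-)=R\Gamma(M,-\otimes E^{\boxtimes k})$, with values in $\mathfrak S_k$-equivariant twisted complexes on $S^k$. Put
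\[K=\Theta_1\Psi,\qquad D=\Theta_{2n-2}(\cO),\qquad F=\Theta_{2n-1}\Psi,\qquad G(A)={\rm Ind}_{\mathfrak S_{2n-2}}^{\mathfrak S_{2n-1}}(A\boxtimes D).\]
We identify functors with their kernels and denote right adjoints by a superscript $R$. Then $\Psi^R\Psi=q^{-2}K$, and $\Theta_k^R\Theta_k$ has kernel $q^{-2n}\Sym^kH$. Evaluation $\Psi A\otimes E\to A$, followed by an element $\gamma\in\End^*(D)$, defines a morphism $f_\gamma$ from a shift of $F$ to $G$.

\begin{proposition}\label{prop:functors}
\begin{enumerate}
\item The unit and the powers of $\bar\sigma\in H^2(M,\cO)$ give $\Psi^R\Psi\cong[n]_q\id$.
\item The space $\End^*(D)$ is even. For some $\gamma\in\End^0(D)$, the map $(f_\gamma,f_\partial):F\oplus F[2]\to G$ is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{proof}
The odd Hochschild cohomology of $M$ vanishes. So Lemma \ref{lem:sym} gives
\[\Theta_{2n-1}^R\Theta_{2n-1}=[n]_q\id,\qquad \Theta_{2n-2}^RD=q^{-2}[2]_q[n]_q\cO .\]
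Also $\Theta_{2n-1}^RG=\Psi\otimes\Theta^R_{2n-2}D$. In particular $\End^*(D)$ is even and $\End^0(F)=\C$.

\emph{Step 1: $F\oplus F[2]$ is a summand of $G$.}
The unit $A\to\Psi A\otimes E[2]$ induces $g:G\to F[2]$. The adjoint of $gf_\partial$ is a map $\Psi\to[n]_q\Psi$. It is the unit $\Psi\to\Psi\Psi^R\Psi$ followed by multiplication by $\partial$, where $\Psi\Psi^R$ has kernel $q^{-2}H$. By Lemma \ref{lem:sym}, the first component of this multiplication is a non-zero multiple of the counit. So $gf_\partial\ne0$, and $f_\partial$ is split injective.

The same argument applies to the family $E^\vee$. The duals of the kernels $F$ and $G$ are the corresponding kernels for $E^\vee$, shifted by $[2n]$ and $[2n-2]$. Hence $F$ is a summand of $G$ as well. By the Krull--Schmidt theorem, $G\cong F\oplus F[2]\oplus G'$. By the formula for $\Theta^R_{2n-1}G$, every map $F\to G$ equals some $f_\gamma$ modulo maps that factor through $f_\partial$. So (2) will follow from $G'=0$.

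\emph{Step 2: $K=q^2[n]_q\id\oplus K'$.}
Unit and evaluation give maps $q^2\id\to K\to\id\otimes H^*(M,\cO)$. Their composite is $c\bar\sigma+\epsilon$ with $c\in\C$ and $\epsilon\in HH^2(S,\alpha)$. Testing on a skyscraper sheaf identifies $c$, up to a non-zero factor, with the component of $\ch_2(E)$ in $H^2(M,\cO)\otimes H^0(S,\Omega^2)$. This component is non-zero, since it induces $H^{0,2}(S)\cong H^{0,2}(M)$. Multiplying by $1,\dots,\bar\sigma^{n-1}$ gives an invertible triangular matrix, and hence the splitting.

\emph{Step 3: $K'=G'=0$.}
Use the heart of objects with phases in $(\varphi-1,\varphi]$, where $\varphi$ is the phase of $E$. For $A,B$ in this heart, $\RHom(B,E)\otimes\RHom(E,A)$ has Tor-amplitude $\ge0$. Its $\mathcal H^0$ is therefore torsion free. It vanishes generically, because $\Hom(E_x,A)\ne0$ for only finitely many $x$. Hence $K$ maps $D^{\ge0}$ to $D^{\ge1}$.

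Let $p(A)$ be the Poincar\'e polynomial of $A$ for this heart, where each cohomology object is measured by its central charge. Order the charges lexicographically, so that non-zero objects of the heart are positive. Then $p$ is subadditive on triangles.

By Mackey's formula, $G^RG$ is the sum of $\End^*(D)\otimes\id$ and a functor built from $\Sym^{2n-3}H$. By Lemma \ref{lem:sym}, the latter is an iterated extension of $q^{-4}K^2$ and the summands of $[n-2]_qK$. On the other hand $G^RG$ has the summand $G'^RG'\oplus q^{-2}[2]_q^2F^RF$, and $F^RF=q^{-2}[n]_qK$. Thus
\[q^4p(G'^RG'A)+[2]_q^2[n]_q\,p(KA)\le q^2[2]_q[n]_q[n+1]_q\,p(A)+p(K^2A)+q^4[n-2]_q\,p(KA).\]
After substituting Step 2, this simplifies to
\[q^4p(G'^RG'A)+[n+2]_q\,p(K'A)\le p(K'^2A).\]
If $K'A\neq0$, the inequality fails in the lowest degree of $K'A$. So $K'=0$, and then $G'=0$.
\end{proof}

\subsection{The generic fibre}
Fix a primitive $a_0\in N$ with $a_0\ne\pm u_0$. From now on, the indices of moduli spaces are primitive vectors of $N$ other than $\pm a_0$.

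\begin{proposition}\label{prop:generic}
The varieties $M_a$ and the complexes $H_{ab}$ deform simultaneously over a complete local ring. Keep the same notation for the geometric generic fibres, and put $W_{ab}=-[H_{ab}]$. Then:
\begin{enumerate}
\item Each $M_a$ has Picard number one, and $M_{u_0}$ is a generic polarized deformation of $X$.
\item $W_{ba}$ is the transpose of $W_{ab}^\vee$, and $W_{aa}|_\Delta=T_{M_a}-2$. With $n=n_a$, the polar part of $\sum c_i(W_{aa})s^{2n-2-i}$ is $[\Delta]s^{-2}$.
\item Let $m_1,\dots,m_p\ge1$ have sum $2n_a-1$, and let $\psi^m$ be the Adams operations. On $M_{b_0}\times\dots\times M_{b_p}$ one has
\begin{equation}\label{eq:Serre}
\chi\Big(M_a,W_{b_0a}^\vee\prod_i\psi^{m_i}W_{b_ia}\Big)=-\frac12\sum_{i:\,m_i=1}W_{b_ib_0}\,\chi\Big(M_a,\prod_{j\ne i}\psi^{m_j}W_{b_ja}\Big).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Take a versal polarized deformation $\mathcal Y\to B$ of $M_{a_0}$. After an \'etale base change its gerbe extends. Let $\Psi$ be the functor for $M_{a_0}$, and let $E\in M_a$. By Proposition \ref{prop:functors}(1), $\Psi E$ has the same $\Ext^{\le1}$ as $E$, and $\Ext^2(\Psi E,\Psi E)=\Ext^2(E,E)\oplus\C\bar\sigma$.

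By functoriality, the image of the semiregularity map of $\Psi E$ is spanned by the classes $\sum(-1)^k\bar\sigma_k$ and $\bar\sigma_1\sum(-1)^ka_k$ on $M_{a_0}$. These are independent. Indeed, in degree four the first lies in a quotient of the representation $a_0^\perp$ of $O(a_0^\perp)$, whereas the second is a non-zero element of $\Sym^2a_0^\perp$. So $\Psi E$ is semiregular. Its Chern character is monodromy invariant, after passing to a finite cover of $B$.

The semiregularity theorem \cite[\S4.2]{Per} now says that the relative moduli stack of twisted complexes on $\mathcal Y$ is smooth over $B$ at $\Psi E$. The functor $\Psi$ identifies $M_a$ with an open and proper part of the special fibre. The completion along it is polarized by a determinant line bundle. So it algebraizes over the completed local ring of $B$, together with its universal complex \cite{Lie}. The resulting family remains open in the moduli stack. The class $\ch_2$ of the universal complex identifies its period map with that of $\mathcal Y$, which gives (1).

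On the special fibre, $\RHom(\Psi E_x,\Psi E_y)=[n_{a_0}]_qH_{ab}$. By Proposition \ref{prop:functors}(1) for $a$ and $b$, the space $\Ext^*(H_{ab},H_{ab})=[n_a]_q[n_b]_qHH^*(S,\alpha)$ is even. Hence the decomposition lifts, and lifts of $H_{ab}$ are unique. In particular Serre duality and the composition maps lift, and $H_{aa}$ keeps its local form along the diagonal.

Now \cite[Lemma 4]{Mar02} gives $c_{2n-1}(W_{aa})=0$ and $c_{2n}(W_{aa})=[\Delta]$. On the blow-up of the diagonal, with exceptional divisor $e$, the class $W_{aa}$ is a bundle of rank $2n-2$ plus $\cO(e)+\cO(-e)-2$. So the higher Chern classes vanish. This proves (2).

For (3), evaluate Proposition \ref{prop:functors}(2) on universal objects in all variables. The maps $f_\gamma$ and $f_\partial$ are then built from composition maps and from classes in $H^*(M_a\times M_a,\Sym^{2n-2}H_{aa})$. These classes lift, since this cohomology is even. The lifted map is an equivariant isomorphism, because it is one on the special fibre. Taking the trace of a permutation of cycle type $(m_i)$ gives \eqref{eq:Serre}, by Atiyah's description of the Adams operations.
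\end{proof}

For the rest of the article we work on this generic fibre, and write $\h_a=\h(M_a)$.

\section{Tautological integrals}\label{sec:integrals}

In this section we determine $\h_a$ up to a filtration.

\subsection{Interpolation}
Put $W_{ba}(t)=\sum\ch_k(W_{ba})t^k$. A \emph{leg} with values in a motive $Y$ is a series $x(t)=g(t)W_{ba}(t)$, where $g=\sum g_it^i$ is a Laurent polynomial with $g_i:\h_b\to Y(i)$. Finite sums over $b$ are allowed. The \emph{pairing} of two legs is $(g(t)\otimes g'(-t))W_{bb'}(t)$.

Restriction to points of two moduli spaces whose indices span $N_\Q$ gives a leg $x^N(t)=a+\cdots$ with values in $N_\Q$. Its pairing is the constant form of $N$. Let $a(t)$ and $\ell(t)$ be its scalar products with $a$ and $Ja$. Call a leg \emph{transverse} if it is divisible by $t$ and its pairing with $x^N$ is zero.

Fix $a$ and $n=n_a$. For legs $x^1,\dots,x^p$, let $\chi_j(m_1,\dots,m_p)$ be the component of $\int_{M_a}\td\cdot\prod x^i(m_i)$ in $\bigotimes Y_i(j)$. It is a polynomial of degree at most $2n+j$, and its top part does not involve $\td$. We always restrict it to the hyperplane $\sum m_i=2n-2$. By Riemann--Roch, \eqref{eq:Serre} expresses its values at integer points with one coordinate $-1$ and the others positive. They are given by pairings and by integrals with two legs fewer.

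\begin{proposition}\label{prop:interp}
Suppose that each leg is $\ell(t)$, $a(t)$ or transverse, and that the pairings of distinct legs are polynomials in $t$. Assume one of the following:
\begin{itemize}
\item exactly two legs are transverse and the others are $\ell(t)$;
\item $\Hom(\one,Y(j))=0$ for $j\le0$ and the target $Y$ of each transverse leg.
\end{itemize}
Then $\chi_j=0$ for $j<0$, and
\[\chi_0=\Gamma:=\Res_{z=0}\frac{dz}{(z(1-z))^{n+1}}\,\E_{P,\tilde C}\Big(\prod x^i(m_i)\Big).\]
Here Wick's rule uses the constant terms of the pairings, and
\[P_m=\sum_i\binom mi\binom{-m-1}iz^i,\qquad \tilde C_{m,m'}=\frac{mm'}{2(m+m')}\big(P_{m-1}P_{m'-1}-P_mP_{m'}\big).\]
\end{proposition}

\begin{proof}
The coefficients of $z^i$ in $P$ and $\tilde C$ are polynomials of degree $2i$. Their top parts are the parts of degree $2i$ of the series $g$ and $C$ in \eqref{eq:C}. So $\Gamma$ has degree at most $2n$, and its top part is given by $\phi$.

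\emph{Step 1: $\Gamma$ satisfies the recursion \eqref{eq:Serre}.}
Put $c=1-2z$. For integers $m,m'\ge1$, $P_m$ is the Legendre polynomial in $c$, and $\tilde C_{m,m'}$ has degree and parity $m+m'$. Further $P_{-1}=1$, $P_{-2}=c$ and $\tilde C_{1,-1}=(c-1)/2$. So $\tilde C_{m,-1}+\frac12\delta_{m,1}$ has degree and parity $m$. The difference of the two sides of the recursion is therefore the residue at $c=1$ of $h(c)\,dc/(1-c^2)^{n+1}$, with $h$ odd of degree at most $2n-1$. This form has equal residues at $\pm1$ and no other pole, so the residue is zero.

Let $\epsilon$ denote $\chi_0-\Gamma$, or $\chi_j$ with $j<0$. We use repeatedly that a polynomial of degree $\le d$ is zero if it vanishes on the integer points of a simplex of edge length $d$. If $\epsilon$ is divisible by $\prod m_i$ and $p\ge2$, this has two consequences:
\begin{itemize}
\item[(A)] If $\epsilon$ vanishes at the integer points with $m_1=-1$ and all other $m_i\ge1$, then it is divisible by $m_1+1$. Here the degree of $\epsilon/\prod m_i$ and the edge length are $2n-p$.
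\item[(B)] If $\epsilon$ is divisible by $(m_1+1)(m_2+1)$ and vanishes at the integer points with all $m_i\ge1$, then $\epsilon=0$. Here both numbers are $2n-p-2$.
\end{itemize}

\emph{Step 2: at most one leg differs from $\ell(t)$.}
If that leg is transverse, the claim holds by assumption. Otherwise the integrals are numbers, and we may work in cohomology, with legs $\zeta(t)$ for any $\zeta\in\widetilde H_\C$. By \eqref{eq:coh}, $\epsilon$ then has degree at most $2n-1$.

First let all legs lie in a proper non-degenerate subspace of $a^\perp$, and use induction on $p$. Add two legs $\zeta(m)\zeta(m')$, where $\zeta\in a^\perp$ is non-isotropic and orthogonal to this subspace. The new $\epsilon$, divided by the product of all variables, has degree at most $2n-p-3$. For $m'=-1$ it vanishes on the simplex $m\ge2$, $m_i\ge1$, of edge length $2n-p-3$. So it vanishes for $m=1$ too. By the recursion, the original $\epsilon$ vanishes at all positive integer points. This settles $p=1$. For $p\ge2$ we conclude by (A), which applies by induction, and (B).

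The same argument applies to one leg $a(t)$ together with legs $\ell(t)$. Indeed, setting the argument of $a(t)$ equal to zero removes that leg, so the required divisibility follows from the previous case.

\emph{Step 3: $r\ge2$ legs differ from $\ell(t)$.}
Use induction on $r$, and write $\epsilon_k$ for the polynomial with these $r$ legs and $k$ legs $\ell(t)$. By induction it is divisible by $\prod m_i$. By (A) it is also divisible by $m_i+1$ for each of the $r$ legs. It vanishes for $k\gg0$, by its degree.

Suppose that $\epsilon_{k+2}=0$. Apply the recursion with the two additional legs $\ell(1)\ell(-1)$. By symmetry, all terms on its right side are equal. Hence $\epsilon_k$ vanishes at the positive integer points, and (B) gives $\epsilon_k=0$.
\end{proof}

\subsection{The motive $V$}

\begin{proposition}\label{prop:V}
There are a motive $V=N_\Q\oplus T$ as in Section \ref{sec:prep} and a leg $x(t)=a+x_1t+\cdots$ with values in $V$ such that $W_{ab}(t)=\la x(-t),y(t)\ra$. Here $x$ and $y$ denote this leg on $M_a$ and on $M_b$. Integration over $M_a$ vanishes on $\D_a^{<2n}$ and equals $\phi$ on $\D_a^{2n}$.
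\end{proposition}

\begin{proof}
The class $W'_{ab}=W_{ab}(t)-\la x^N(-t),y^N(t)\ra$ has the form $-t^2B_{ab}+O(t^3)$, since codimensions $0$ and $1$ can be checked in cohomology. The legs $t^{-1}W'$ are transverse, and their pairing is $B+O(t)$. Apply Proposition \ref{prop:interp} to two of them and $2n-2$ legs $\ell(t)$. It gives
\[\int_{M_a}B_{ba}B_{b'a}\,\ell_a^{2n-2}=c_aB_{bb'},\qquad c_a\in\Q^\times.\]
Thus $c_{u_0}^{-1}B_{u_0u_0}\ell^{2n_{u_0}-2}$ is a projector on $M_{u_0}$, through which every $B_{ab}$ factors. Let $T$ be its image, twisted to weight zero, with the form given by $B$. It realizes primitive cohomology of degree two. So $\dim T=22$, and $\Hom(\one,T(j))=0$ for $j\le0$.

Project $t^{-1}W'$ to $T$. The pairing of this leg is the form of $T$ plus terms of positive degree in $t$. These are nilpotent, because $\Hom(T,T(j))=0$ for $j\gg0$. Multiplying by the inverse square root of the pairing gives a leg $x^T$ with constant pairing. Put $x=x^N+x^T$.

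The remainders $W''_{ab}=W_{ab}(t)-\la x(-t),y(t)\ra$ are divisible by $t^3$. Suppose that $t^k$ is the lowest power occurring in any of them. Apply Proposition \ref{prop:interp} to $t^{-1}W''$, $t^{1-k}W''$ and $2n-2$ legs $\ell(t)$. Then $\chi_0=0$, because the first leg is divisible by $t^2$. But $\Gamma$ is a non-zero multiple of the coefficient of $t^k$. Hence $W''=0$.

The last claim follows by taking top parts in Proposition \ref{prop:interp} and using \eqref{eq:inv}.
\end{proof}

Give the part of degree $p$ of $\D_a$ and of $R_a$ the twist $(-p)$. A component of a morphism that maps the twist $(-p)$ to the twist $(-p')$ has \emph{order} $p-p'$. A morphism is \emph{filtered} if it has no components of negative order and its part of order zero, the \emph{leading term}, is standard. It is \emph{homogeneous} if it equals its leading term.

\begin{corollary}\label{cor:filtered}
There is an isomorphism $\h_a\cong\bigoplus R_a^p(-p)$ for which the evaluation $\rho:\D_a\to\h_a$, the product and the integral are filtered. Their leading terms are the quotient map, the product of $R_a$ and $\phi$.
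\end{corollary}

\begin{proof}
Truncate $\D_a$ in a large degree, and write $c_{2n}(W_{aa})=\sum c'\otimes c''\in\D_a\otimes\D_a$. This class is the diagonal, so $h\mapsto\sum c'\int c''h$ is a section of $\rho$. The associated projector $\Pi$ of $\D_a$ is filtered by Proposition \ref{prop:V}.

Its leading term $\Pi_0h=\sum c'\phi(c''h)$ factors through $R_a$ and satisfies $\phi(\Pi_0h\cdot h')=\phi(hh')$. Hence the image of $\Pi_0$ is $R_a$. The unipotent map $\Pi\Pi_0+(1-\Pi)(1-\Pi_0)$ carries it to the image of $\Pi$.
\end{proof}

We call such an isomorphism a \emph{splitting}. It may be changed by any automorphism of the form $1+(\text{positive order})$. We always use the same splitting for $a$ and $-a$.

\section{Multiplicativity}\label{sec:mult}

It remains to find a splitting for which the product is homogeneous.

\subsection{Lagrangian correspondences}
Let $u$, $v$ and $w=u+v$ be primitive, and put $k=\la u,v\ra$ and $\lambda=\la Ju,v\ra$. Set $c(x,y;s)=\sum c_i(W_{uv})s^{k-i}$, a series whose coefficients are polynomials in $x$ and $y$. Define $\delta:\D_w\to\D_u\otimes\D_v$, of degree $1-k$, by
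\[\delta h=\Res_s\frac{h(x+e^{st}y)}{c(x,y;s)},\]
where $\Res_s$ is the coefficient of $s^{-1}$. Under this substitution
\begin{equation}\label{eq:ell}
\ell_w=\frac{\la u,w\ra}{u^2}\ell_u+\frac{\la v,w\ra}{v^2}\ell_v+\lambda s .
\end{equation}

We fix $u$ and $k$ and let $\lambda$ grow. A statement holds \emph{for almost all $v$} if, in any prescribed range of degrees, it holds for all but finitely many such $v$. \emph{Large} means all but finitely many vectors.

Let ${\rm div}(u)>0$ generate $\la u,N\ra$; it divides the discriminant of $N$. Call $k$ \emph{admissible} if $k=j\,{\rm div}(u)$ with $j$ prime to $6$, and $k\ne\pm u^2$. In this case there are infinitely many $v$ with $v$ and $v\pm u$ primitive. Indeed, only the finitely many primes dividing $k(k-u^2)(k+u^2)$ impose conditions along the line $\la u,v\ra=k$, and none of them excludes every residue class.

\begin{proposition}\label{prop:Z}
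For almost all $v$ there is a cycle $Z$ of middle dimension on $M_u\times M_v\times M_w$ such that:
\begin{enumerate}
\item The map $Z^*:\h_w\to\h_u\otimes\h_v(1-k)$ commutes with multiplication by $\zeta_1$ for $\zeta\in T$. On the tensor product, $\zeta_1$ acts as $\zeta_1\otimes1+1\otimes\zeta_1$.
\item In the prescribed range of degrees, $Z^*\rho=(\rho\otimes\rho)\delta$. Up to sign, the same holds when $Z$ is viewed as a correspondence for $v=(-u)+w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume that the phase of $u$ is smaller than that of $v$; the other case is symmetric. Consider non-split triangles $E_x\to E\to E_y$ with $x\in M_u$ and $y\in M_v$. Let $B_v\subset M_v$ be the closed set of those $y$ for which some such $E$ does not lie in $M_w$. We claim that its codimension tends to infinity. By semicontinuity it suffices to check this on the special fibre.

There such an $E$ has $m\ge2$ stable factors. Their classes project to $p_iu+q_iv\in N$ with $p_i,q_i\ge0$ and $\sum p_i=\sum q_i=1$. No $q_i$ is zero, since a stable quotient with the phase of $u$ would split the triangle. So $q_i\ge1/(|u||v|)$. The moduli spaces of the factors therefore have total dimension at most
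\[\sum(p_iu+q_iv)^2+2m\le w^2+2|k|+2m-(m-1)|v|/|u| .\]
Mukai's symplectic form is induced by $\ch_2$, so it is additive in triangles. Its rank on a component of $B_v$ is thus at most this number plus $\dim M_u$. It is also at least $\dim M_v$ minus twice the codimension. This proves the claim. Rotating the triangles gives $B_w\subset M_w$ with the same property.

On the generic fibre, where triangles are taken on $\mathcal Y$, let $\mathcal T$ be the scheme of triangles $E_x\to E_z\to E_y$ with $y\notin B_v$ or $z\notin B_w$. Let $Z$ be the closure of the image of its fundamental cycle. On $\mathcal T$ the classes $W$ are additive, so $z=x+e^{st}y$ up to rescaling, where $\pm s$ is the tautological divisor. In particular $\zeta_1$ is additive.

This additivity extends to a smooth compactification of each component. Indeed, the difference is a cycle of codimension two on the product with $M_{u_0}$, supported over the boundary. The projector onto $T$ kills such cycles, because it kills $\CH^{\le1}(M_{u_0})$ and $H^1(M_{u_0})=0$. This gives (1). It also shows that the image of $\mathcal T$ is isotropic.

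Over $M_u\times(M_v\setminus B_v)$, the scheme $\mathcal T$ is $\mathbb P(\Ext^1(E_y,E_x))$. It is finite over its image in the triple product. Otherwise a complete curve in a fibre would carry a triangle $E_x\otimes\cO(1)\to E_z\otimes L\to E_y$ with $0<\deg\cO(1)\le\deg L\le0$. So its dimension is at most $n_u+n_v+n_w=2n_u+2n_v+k-1$.

The complex $\RHom(E_y,E_x)$ has amplitude $[1,2]$. Hence $\mathbb P(\Ext^1)$ is the zero scheme of a section on a projective bundle, and we have just seen that it has the expected dimension. The Segre class formula gives $Z^*=\pm\delta$ over this open set, and we fix the sign of $Z$ accordingly. The identity in bounded degree concerns cycles of bounded codimension, so it extends across $B_v$. The same argument applies with $B_w$.
\end{proof}

Write $\delta_\circ h\in\D_u$ for the value of $\delta h$ at $y=v$, and $\delta_\zeta h$ for its derivative there in the direction $t\zeta$. These are the components of $\delta h$ of degrees $0$ and $1$ on $M_v$. With $\Xi=s^{-k}\exp\sum_{i\ge1}(i-1)!\,v_is^{-i}$,
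\begin{equation}\label{eq:low}
\delta_\circ h=\Res_s\Xi\,h(x+e^{st}v),\qquad
\delta_\zeta h=\Res_s\Xi\,\Big(\partial_\zeta h-h\sum_{i\ge0}i!\,\zeta_is^{-i-1}\Big).
\end{equation}
Let $m=e+1-k\ge2$ and $\zeta\in T$. From \eqref{eq:ell} we read off the leading coefficients in $\lambda$, up to non-zero factors:
\begin{equation}\label{eq:lead}
\delta_\circ\ell_w^e\sim\ell_u^m,\qquad\delta_u\ell_w^e\sim(u^2+e)\,\ell_u^{m-1},\qquad\delta_\zeta\ell_w^e\sim\ell_u^{m-2}\zeta_1 .
\end{equation}

\subsection{Two rigidity lemmas}
In both lemmas the maps $\theta_a$ may take values twisted by a fixed motive, which we omit from the notation. By Proposition \ref{prop:Z}, $\delta$ descends in bounded degree to a map $R_w\to R_u\otimes R_v$.

\begin{lemma}\label{lem:generate}
Let $\theta_a:\D_a\to R_a$ satisfy $(\theta_u+\theta_v)\delta=\delta\theta_w$ for $k>0$ and almost all $v$. Suppose that the components of $\theta_a$ in $R^0_a$ and $R^1_a$ vanish for large $a$, and that for each $e$ one has $\theta_a\ell_a^e=0$ for large $a$. Then all $\theta_a$ vanish.
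\end{lemma}

\begin{proof}
Choose $o$ and $o'$ on the two isotropic lines of $N_\C$, scaled so that $\la o,a\ra=\la o,o'\ra=1$. On the slice $o_1=0$, the algebra $\D_a$ is freely generated by $l=o'_1$, the $o_i$ with $i\ge2$, and the \emph{outer} variables: the $\zeta_i$ with $\zeta\in T$, and the $o'_i$ with $i\ge2$. Here $l$ is a multiple of $\ell_a$. A polynomial in these variables defines an element of each $\D_a$, depending rationally on $a$. Call a power series \emph{good} if each of its homogeneous parts is killed by $\theta_a$ for large $a$. Thus $e^l$ is good.

Let $h$ be good, $u$ arbitrary and $k>0$ admissible. Then $\theta_u$ kills $\delta_\circ h$ and $\delta_\zeta h$ for infinitely many $\lambda$. These are rational functions of $\lambda$, so we may specialize to $v=ko$. The substitution in \eqref{eq:low} is then $l\mapsto l+ks$, $o'_i\mapsto o'_i+ks^i/i!$, and it fixes the other variables.

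If $G$ is a series in the $o_i$, we get $\delta_\circ(e^lG)=e^lGf_k$ with $f_k=\Res_s\Xi e^{ks}$. Divided by its constant term,
\[f_k=1+k\sum_{i\ge2}(i-1)!\,r_i(k)\,o_i+(\text{higher powers}),\qquad r_i(k)=\frac{k^i}{k(k+1)\cdots(k+i-1)}.\]
All coefficients are rational in $k$. So if $e^lG$ is good, then every $\theta_u$ kills $e^lGf_k$ for all $k>0$. The functions $1,kr_2,kr_3,\dots$ are linearly independent. Hence the $f_k$ generate a dense subalgebra of $\C[[o_2,o_3,\dots]]$, and every $\theta_u$ kills all polynomials without outer variables.

Suppose the same is known for at most $r$ outer variables, and let $G$ be a monomial with exactly $r$. Modulo such polynomials and up to a scalar,
\[\delta_\zeta(e^lG)=e^lG\sum_ii!\,\zeta_i\big(r_{i+1}(k)+\text{terms in the ideal }(o_2,o_3,\dots)\big)\]
for $\zeta\in T$ or $\zeta=o'$. The $r_{i+1}$ are linearly independent. Descending induction on the number of factors $o_i$, in each degree, gives the claim for $r+1$.
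\end{proof}

For the second lemma we need vectors in $T$, and we adjoin them formally. Regard $\bigoplus_m\Hom(\Sym^m(T\oplus T)\otimes Y,Y')$ as the space of morphisms $Y\to Y'$ that depend polynomially on $\xi,\xi'\in T$. It is a module over the polynomial ring in the three scalar products of $\xi$ and $\xi'$. Extend scalars to the algebraic closure of its fraction field. This gives the \emph{extended category}, in which we may take $\xi$ and $\xi'$ to be orthonormal.

\emph{A finite linear system for morphisms of motives has a solution if it has one in the extended category.} To see this, project to the fraction field and clear denominators. The right side is then multiplied by a non-zero polynomial in the scalar products. A non-zero homogeneous part $\Sym^m(T\oplus T)\to\one$ of this polynomial has a standard section, as one checks for $T=\C^{22}$. Composing with the section gives a solution. In particular, the extension is faithful.

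From now on we write $\xi$ and $\zeta$ also for the divisors $\xi_1$ and $\zeta_1$. Let $\slt(\xi)$ be the Lefschetz triple of $\xi$ on $R_a$.

\begin{lemma}\label{lem:scalar}
In the extended category, let $\theta_a$ be self-adjoint endomorphisms of $R_a$ of degree zero that commute with $\xi$, with $\theta_a1=0$ and $\theta_{-a}=-\theta_a$. Suppose that for all $k$ and almost all $v$ there is a scalar $\sigma$ with $(\theta_u+\theta_v)\delta=\delta(\theta_w+\sigma)$. Then all $\theta_a$ vanish, and $\sigma=0$ for $k>0$ and almost all $v$.
\end{lemma}

\begin{proof}
Each $\theta_a$ commutes with $\slt(\xi)$, whose lowering operator sends $\ell^m$ to a non-zero multiple of $\xi\ell^{m-2}$. So if $\ell^m$ is an eigenvector and $2\le m\le n_a$, then $\ell^{m-2}$ is an eigenvector with the same eigenvalue.

\emph{Step 1: $\ell_u$ is an eigenvector for large $u$.}
Take an admissible $k$ of bounded size with $m=1-k\ge4$. The element $\delta1$ is an eigenvector of $\theta_u+\theta_v$. So $\theta_u$ preserves the line through $\delta_\circ1$ and the span of the $\delta_\zeta1$. Letting $\lambda\to\infty$ in \eqref{eq:lead}, we find that it preserves $\C\ell^m$ and $\ell^{m-2}R^1_u$. If $m$ is odd we are done.

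Let $m$ be even, and scale $\ell$ to have square one. For $i,j\in\{0,m-2\}$ and $\zeta\in T$ orthogonal to $\xi$, write $\theta\ell^{i+1}=\ell^i\alpha_i$ and $\theta(\ell^j\zeta)=\ell^j\beta_j$. Compute $\phi(\xi^{2n-i-j-2}\,\theta(\ell^{i+1})\,\ell^j\zeta)$ in two ways, using self-adjointness and Wick's rule. This gives
\[\la\alpha_i,\zeta\ra=(i+j+1)\la\beta_j,\ell\ra .\]
Since $(m-1)^2\ne2m-3$, these four equations force $\la\alpha_0,\zeta\ra=0$. Also $\la\alpha_0,\xi\ra=0$, because $\theta\xi=0$.

\emph{Step 2: $\theta_u$ vanishes on $R_u^1$ for large $u$.}
Let $\sigma_a$ be the eigenvalue of $\ell_a$. Apply the limit argument to $\delta_\circ1$ and $\delta_\circ\ell_w$. It shows that each $\ell_a^e$ is an eigenvector for large $a$, with eigenvalue $0$ or $\sigma_a$ according to the parity of $e$.

Now let $k=\pm{\rm div}(u)$ and $m=e+1-k\ge2$. Then $\delta\ell_w^e$ is an eigenvector of $\theta_u+\theta_v$, say with eigenvalue $\mu$. We pair its components with eigenvectors in $R_u$; by \eqref{eq:lead} these pairings are non-zero for almost all $\lambda$.
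\begin{itemize}
\item For odd $m$, pair $\delta_\circ\ell_w^e$ with $\ell\xi^{2n-m-1}$, and $\delta_u\ell^e_w$ with $\xi^{2n-m+1}$. This gives $\sigma_u=\mu=\sigma_v$.
\item For even $m$, pairing $\delta_\circ\ell_w^e$ with $\xi^{2n-m}$ gives $\mu=0$. Pairing $\delta_\zeta\ell_w^e$ with $\zeta'\xi^{2n-m}$ then gives $\theta_u=-\theta_v$ on $T$.
\end{itemize}
Both relations hold for $v$ and for $-v$. As $\theta_{-v}=-\theta_v$, the claim follows.

Finally let $u$ be arbitrary and $k>0$. Since $\delta\ell_w^{k-1}=\lambda^{k-1}$, we get $\sigma=0$. Now Lemma \ref{lem:generate} applies.
\end{proof}

\subsection{Homogeneity of divisors}
For a divisor $\zeta\in a^\perp$, let $\dot\zeta$ be the part of order one of multiplication by $\zeta$ on $\h_a$. It is an endomorphism of $R_a$ of degree zero.

\begin{lemma}\label{lem:pure}
Suppose that $\dot\xi$ commutes with $\slt(\xi)$ on every $R_a$. Then the Poincar\'e pairings have no part of order one. For almost all $v$, neither has $Z^*$.
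\end{lemma}

\begin{proof}
Let $\beta=\beta_0+\beta_1+\cdots$ be a filtered pairing for which $\xi+\dot\xi$ is self-adjoint modulo order two. View $\beta$ in the tensor product representation of $\slt(\xi)$. Then $\beta_0$ is invariant, $\beta_1$ has negative weight, and $\xi\beta_1+\dot\xi\beta_0=0$. The second term is invariant and the first lies in the image of $\xi$. So both vanish, and $\beta_1=0$. This proves the first claim.

The pairing $\beta(g,h)=\int g\cdot Z^*h$ need not be filtered, so we restrict it. On both $R_w$ and $R_u\otimes R_v$, let $R^{[d]}$ be the $\slt(\xi)$-submodule generated by the degrees $\le d$. Let $L$ be the actual multiplication by $\xi$. Define a map $\iota$ from $R^{[d]}$ to the motive by
\[\iota(\xi^ih)=L^ih-iL^{i-1}\dot\xi h\]
for primitive $h$ and $i$ in the Lefschetz range. Modulo order two, $\iota$ is the inclusion and $L\iota=\iota(\xi+\dot\xi)$.

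By Proposition \ref{prop:Z}, $\beta$ is filtered as soon as \emph{one} of its arguments is restricted along $\iota$. So errors of order two remain of order two, and the first paragraph applies to $\beta(\iota g,\iota h)$. Since the Poincar\'e pairing is perfect on $R^{[d]}$, the second claim follows.
\end{proof}

\begin{proposition}\label{prop:first}
There are splittings for which $\dot\ell_a=0$ and $\dot\zeta$ is a scalar $\gamma_a(\zeta)$ for $\zeta\in T$. Moreover $\gamma_w=\gamma_u+\gamma_v$ for $k>0$ and almost all $v$.
\end{proposition}

\begin{proof}
A change of splitting adds to $\dot\xi$ an arbitrary commutator with $\xi$. So in the extended category we may assume that $\dot\xi$ commutes with $\slt(\xi)$. By Lemma \ref{lem:pure}, each $\dot\zeta$ with $\zeta\in T$ is then self-adjoint and commutes with $\delta$.

Lemma \ref{lem:scalar}, applied to $\dot\xi-\dot\xi(1)$, shows that $\dot\xi$ is a scalar. Hence $[\dot\zeta,\xi]=[\dot\xi,\zeta]=0$, and the same lemma applies to $\dot\zeta-\dot\zeta(1)$. The existence of a splitting with scalar $\dot\zeta$ is a linear problem. So it descends to the original category. We work there from now on, and Lemma \ref{lem:pure} still applies. The additivity of $\gamma$ follows because $\delta\neq0$ for $k>0$.

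Now $\dot\ell$ commutes with all $\zeta\in T$, hence with $\slt(\xi)$, and hence with $\so(T)$. Let $\eta_a:\D_a\to R_a$ be the part of order one of $\rho$. It has degree $-1$, and
\[\dot\ell=\eta\ell-\ell\eta,\qquad(\eta_u+\eta_v)\delta=\delta\eta_w,\]
the second relation by Lemma \ref{lem:pure}.

The Casimir operator $\Omega$ of $\so(T)$ acts on morphisms between tensor constructions on $T$. It commutes with composition and tensor product by standard morphisms. On $T^{\otimes i}$ with $i\le3$ it is semisimple, and its kernel is a sum of copies of $\one$. Since $\Hom(\one,\one(1))=0$, there is a polynomial $P$ with $P(0)=1$ such that $P(\Omega)$ kills $\Hom(T^{\otimes i},\one(1))$ for $i\le3$.

Put $\theta=P(\Omega)\eta$. As $\Omega\dot\ell=0$, it satisfies the same two relations as $\eta$. It vanishes on $\D_a^{\le2}$, so it has no components in $R^0_a$ or $R^1_a$. Let $k<0$ be admissible and $m=1-k$. By \eqref{eq:lead} with $e=0,1,2$, the map $\theta_u$ kills $\ell^m$, $\ell^{m+1}$ and $\ell^{m+2}$. So $\dot\ell$ kills $\ell^m$ and $\ell^{m+1}$. It commutes with $\slt(\xi)$, so for large $u$ it kills all lower powers, and then so does $\theta_u$. Lemma \ref{lem:generate} gives $\theta=0$, whence $\dot\ell=0$.
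\end{proof}

\begin{corollary}\label{cor:hom}
In the extended category there are splittings for which multiplication by $\ell_a$ is homogeneous. For $k>0$ and almost all $v$, both maps of Proposition \ref{prop:Z}(2) are then homogeneous.
\end{corollary}

\begin{proof}
Multiplication by $\ell$, $\xi-\gamma(\xi)$ and $\xi'-\gamma(\xi')$ gives three commuting operators without terms of order one. Their leading terms span the abelian nilradical $\mathfrak n$ of a parabolic subalgebra of $\so(5)$, which acts on $R_a$ by Proposition \ref{prop:standard}. Their terms of lowest positive order $j\ge2$ form a $1$-cocycle of $\mathfrak n$, with values in the endomorphisms of degree $1-j<0$.

By Kostant's theorem \cite{Kos}, for the irreducible module of highest weight $(\lambda_1,\lambda_2)$ the group $H^1(\mathfrak n,-)$ is represented by cocycles with values in degree $\lambda_2\ge0$. So our cocycle is a coboundary, and a change of splitting removes it. After finitely many steps the three operators are homogeneous.

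By the additivity of $\gamma$, the map $Z^*$ commutes with $\xi-\gamma(\xi)$. Its components of positive order have negative weight for $\slt(\xi)$, so they vanish. In bounded degree it has no components of negative order, by Proposition \ref{prop:Z}(2). The second map is treated in the same way.
\end{proof}

\subsection{Proof of Theorem \ref{thm:motive}}\label{ssec:end}
Use the splittings of Corollary \ref{cor:hom}. By \eqref{eq:ell}, the map $\delta$ remains homogeneous when we insert any homogeneous polynomial in $s$, $\ell_u$ and $\ell_v$ under the residue.

Fix $u$ and an admissible $k>2u^2+1$. Choose $v$ far out, with $v$ and $v\pm u$ primitive. Apply to $1\in\h_v$ first the maps for $v=(-u)+w$, and then those for $w=u+v$. Let $x'$ be the leg on the first copy of $M_u$, and use
\[c(x',x+e^{st}y;r-s)=c(x',x;r-s)\,c(x',y;r).\]
We find that the class
\[\Res_s\Res_r\;r^m\,c(x',x;r-s)\,\frac{c(x',y;r)}{c(x,y;s)}\qquad(|r|>|s|)\]
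on $M_u\times M_u\times M_v$ is homogeneous for all $m$ in a prescribed range.

By Proposition \ref{prop:generic}(2), $c(x',x;r-s)$ is $[\Delta](r-s)^{-2}$ plus a polynomial of degree $u^2$. The polynomial contributes nothing, since $1/c(x,y;s)=O(s^{-k})$. So the class equals
\[[\Delta]\cdot\Res_s\frac{\partial_s\big(s^mc(x,y;s)\big)}{c(x,y;s)}=(-1)^mm!\,[\Delta]\cdot\ch_m(W_{uv}).\]
For $m=0$ this says that the diagonal is homogeneous. Therefore multiplication by $\ch_m(W_{uv})$ is a homogeneous map $\h_u\to\h_u\otimes\h_v(m)$.

Project $\h_v$ to its summands of degrees $0$ and $1$. We obtain classes on $M_u$ whose multiplication operators are homogeneous. Their leading terms are $v_m$ and, up to sign, the $\zeta_{m-1}$ with $\zeta\in v^\perp$. These generate $R_u$, so the classes generate $\h_u$. Hence the product of $\h_u$ is homogeneous, for every $u$.

The same argument shows that $\ch_m(W_{u,v-u})$ is homogeneous. Apply to $\ch_m(W_{uv})$ the map for $v=u+(v-u)$, with $s^{k-u^2-1}$ inserted. The result is $\ch_m(W_{uu})$ plus a polynomial in the lower $\ch_i(W_{uu})$, the $\ch_i(W_{u,v-u})$ and the polarizations. By induction $\ch_m(W_{uu})$ is homogeneous. So is its restriction $\ch_m(T_{M_u})$ to the diagonal.

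Now take $u=u_0$, and let $\mathsf h$ be the grading operator. It is a derivation, and $\mathsf h\ch_m(T_{M_u})=m\ch_m(T_{M_u})$. It differs by terms of positive order from the grading of the rational splitting in Corollary \ref{cor:filtered}. These conditions are linear in $\mathsf h$. So they have a solution in the original category, with rational coefficients. Its eigenspaces give a splitting in which the product and the Chern characters equal their leading terms. This proves the theorem for $M_{u_0}$.

The assertion consists of finitely many identities between cycles on powers of $M_{u_0}$. Specialization is compatible with products, pull-backs, proper push-forwards and Chern classes (cf.\ \cite[\S2.2]{Rie14}). Since $M_{u_0}$ is a generic polarized deformation of $X$, the assertion holds for $X$. \qed

\end{document}
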